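\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{exa}{Example}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\WF{{\rm WF}}
\def\Im{{\rm Im}\,}
\def\supp{{\rm supp}\,}
\def\pa{\partial}
\def\ep{\varepsilon}
\def\si{\sigma}
\def\cM{{\mathcal M}}
\def\cP{{\mathcal P}}
\def\cT{{\mathcal T}}
\def\cE{{\mathcal E}}
\def\cB{{\mathcal B}}
\def\cG{{\mathcal G}}

\begin{document}

\title[Singularities for hyperbolic mixed problems]{Propagation of singularities for well posed hyperbolic mixed problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider hyperbolic mixed problems with $C^\infty$ coefficients and noncharacteristic boundary. We prove that if the problem is locally solvable with solutions vanishing in the past, then $C^\infty$ singularities propagate along generalized broken rays determined by the principal symbol and the Lopatinski determinant. Nothing is assumed about the multiplicities of the characteristics, the glancing set or the real zeros of the Lopatinski determinant, and the problem need not be symmetric. In particular, the result applies to the strictly hyperbolic problems of Kreiss and Sakamoto at arbitrary glancing points.
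\end{abstract}

\subjclass[2020]{Primary 35A21, Secondary 35L35, 35L50}
\keywords{Mixed Problem, Propagation of Singularities, Multiple Characteristics, Lopatinski Determinant}

\maketitle

\section{Introduction}

This paper is concerned with the singularities of solutions of a mixed problem
\[
Pu=f\ \text{ in }X,\qquad Bu=g\ \text{ on }\pa X=X\cap\{x=0\}.
\]
Here $X$ is a relatively open subset of $\{(x,y):x\ge0,\ y=(t,y')\in\R^n\}$, and
\[
P=D_x^m+\sum_{j<m,\ j+|\alpha|\le m}a_{j\alpha}(x,y)D_x^jD_y^\alpha,\qquad D=-i\pa,
\]
is an $N\times N$ system. The operator $B$ has $\mu$ rows, which are differential operators of arbitrary orders, of order less than $m$ in $D_x$. All coefficients are $C^\infty$ up to the boundary. The dual variables are $\xi$ and $\eta=(\tau,\eta')$, and we put $z=(y,\eta)$. Let $P_m$ be the principal symbol and $p=\det P_m$. Freezing $z$ in the principal parts and taking ${}^t(u,D_xu,\dots,D_x^{m-1}u)$ as the unknown, we obtain a system $D_x-A(x,z)$ of size $d=mN$, with $\det(\xi-A)=p$, and a $\mu\times d$ boundary matrix $b(z)$. We make three assumptions.
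\begin{itemize}
\item[(H)] For $(x,y)\in X$ and real $(\xi,\eta')$, the polynomial $\tau\mapsto p$ has degree $d$ and only real roots.
\item[(L)] For $\Im\tau<0$ and real $(y,\eta')$, the matrix $b(z)$ maps $E^+(z)$ bijectively onto $\C^\mu$. Here $E^+(z)$ is the spectral subspace of $A(0,z)$ for the upper half plane.
\item[(W)] Every point of $X$ has a neighborhood $\omega$ in $X$ with the following property. If $s\in\R$, and if $f,g$ are smooth, have compact support in $\omega$ and vanish for $t<s$, then the problem has a solution $u\in L^2_{\rm loc}(\omega)$ vanishing for $t<s$.
\end{itemize}
Functions on $\omega$ are considered up to the boundary. Conditions (H) and (L) are the classical necessary conditions for well-posedness (see \cite{IP}, \cite{Ka} for the precise statements). Condition (W) is the existence part of well-posedness, with an arbitrary loss of derivatives. It holds for the uniformly stable problems of Kreiss \cite{Kr} and Sakamoto \cite{Sa}. For weakly stable problems we refer to \cite{Co}.

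Our aim is to describe how $C^\infty$ singularities propagate under these assumptions alone. So far this question has been answered for particular classes. Transversal reflection is treated in \cite{T1}, and boundary waves at non-glancing points in \cite{W2}. For scalar equations of second order Melrose and Sj\"ostrand \cite{MS} allow glancing of any order, and general boundary conditions are discussed in \cite{Es}. For systems there are parametrices near nondegenerate diffractive and gliding points (see \cite{T2}, \cite{Ku} and the references there). Ivrii \cite{I1}, \cite{I2} treated symmetric systems with dissipative boundary conditions by energy methods. These arguments rely either on a normal form or on a positive energy. Theories which need neither have been developed for constant coefficients \cite{ABG}, \cite{W1}, in the analytic category \cite{KK}, \cite{S1}, \cite{KT}, and in Gevrey classes \cite{Br}, \cite{W3}, \cite{KW}. For $C^\infty$ coefficients the general case has, to our knowledge, remained open. This is so even for strictly hyperbolic problems satisfying the uniform Lopatinski condition.

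To describe the rays we need two families of cones. We write $H_\phi$ for the Hamilton field of $\phi$ and put $e=H_t=-\pa/\pa\tau$. For a cone $\Gamma$ let
\[
\Gamma^\circ=\{Y:\ \ell(Y)\ge0\ \text{for all linear forms $\ell$ with }H_\ell\in\Gamma\}.
\]
At a zero $\rho$ of $p$ with $x>0$, the localization $p_\rho$ is the first nonzero homogeneous term of the Taylor series of $p$. It is hyperbolic with respect to $e$ (\cite{IP}, \cite[Lemma 1.3.1]{H1}). The component $\Gamma(\rho)$ of $e$ in $\{p_\rho\ne0\}$ is an open convex cone, and $p_\rho(w+iv)\neq0$ for real $w$ and $v\in\Gamma(\rho)$ (\cite[Section 12.4]{H2}). We put $C(\rho)=\Gamma(\rho)^\circ$.

Now let $z_0\in T^*\pa X\setminus0$, and let $\xi_1,\dots,\xi_l$ be the distinct real roots of $p(0,\cdot,z_0)$. The localization of $p|_{x=0}$ at $(z_0,\xi_j)$ defines in the same way a cone $\Gamma(z_0,\xi_j)\subset\R^{2n}\times\R$. Set
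\[
\dot\Gamma(z_0)=\{v\in\R^{2n}:\ \text{for every $j$ there is $\kappa_j$ with }(v,\kappa_j)\in\Gamma(z_0,\xi_j)\}.
\]
We extend the coefficients almost analytically. Let $v\in\dot\Gamma(z_0)$, let $z$ be real and close to $z_0$, and let $\si>0$ be small. We shall see that the roots of $p(0,\cdot,z+i\si v)$ near $\xi_j$ avoid the line $\Im\xi=\si\kappa_j$. Let $E^+(z+i\si v)$ be the spectral subspace of $A(0,z+i\si v)$ for the roots lying above these lines and the roots close to the nonreal roots of $p(0,\cdot,z_0)$ in the upper half plane. Let $\Delta$ be the modulus of the Lopatinski determinant $\det(b|_{E^+})$, computed in an orthonormal basis. We define $\Gamma_b(z_0)$ as the interior of the set of $v\in\dot\Gamma(z_0)$ such that for every $R$ there is $k$ with
\begin{equation}\label{1.1}
\Delta\big(z_0+\si(w+iv')\big)\ge\si^k,\qquad w\in\R^{2n},\ |w|\le R,\ v'\in[e,v],\ 0<\si<1/k,
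\end{equation}
and we put $C_b(z_0)=\Gamma_b(z_0)^\circ$. Notice that \eqref{1.1} is a condition at the single point $z_0$. Cones of this type were used for constant coefficients by Wakabayashi \cite{W1}.

Let $\Sigma$ be the union of $\{p=0,\ x>0,\ \eta\ne0\}$ and $T^*\pa X\setminus0$. A sequence $(x_\nu,\xi_\nu,z_\nu)$ converges to a boundary point $z$ if $x_\nu\to0$ and $z_\nu\to z$. Since $\xi=O(|\eta|)$ on $p=0$, the space $\Sigma$ is locally compact. If $u$ is an extendible distribution with $Pu\in C^\infty(X)$, then $u$ is smooth in $x\geq 0$ with values in distributions of $y$. As in \cite{MS}, a boundary point $z_0$ is outside $\WF(u)$ if some tangential pseudodifferential operator, elliptic at $z_0$, makes $u$ smooth up to the boundary. Together with the interior wave front set this defines a closed set $\WF(u)\subset\Sigma$.

A \emph{ray} is a curve $\gamma(t)$ in $\Sigma$, parametrized by the coordinate $t$, whose components $x(t),z(t)$ are locally Lipschitz and which has two properties.
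\begin{itemize}
\item[(i)] Where $x(t)>0$, the curve is locally Lipschitz and $\dot\gamma\in C(\gamma)$ almost everywhere.
\item[(ii)] If $x(t_\nu)=0$, $t_\nu\ne t$ and $t_\nu\to t$, then every limit point of $(z(t_\nu)-z(t))/(t_\nu-t)$ belongs to $C_b(z(t))$.
\end{itemize}
Property (i) defines the generalized Hamilton flow of Wakabayashi \cite{W3}. By (ii), a ray meets the boundary at an isolated time whenever $C_b=\{0\}$ at the point of contact. Our main result is Theorem \ref{main}. It says that under (H), (L) and (W) every point of $\WF(u)\setminus\WF(Bu)$ is the endpoint of a ray contained in $\WF(u)$, and that this ray continues into the past as long as it stays in $\Sigma\setminus\WF(Bu)$. We now compute the boundary cone in three cases.

\begin{exa}\label{ex1}
Let $p$ be strictly hyperbolic, and assume the uniform Lopatinski condition $\Delta(z+i\si e)\ge c>0$. Each real eigenvalue of $A(0,z_0)$ has a single Jordan block, and a Jordan block has only one invariant subspace of each dimension. Hence $E^+(z_0+\si(w+iv))$ converges as $\si\to0$, locally uniformly, to a space independent of $w$ and of $v\in\dot\Gamma(z_0)$. So $\Gamma_b=\dot\Gamma$. A simple root $\xi_j$ puts no restriction on $v$, while a multiple root restricts $v$ to a half space. Therefore $C_b(z_0)$ is the convex cone spanned by the gliding vectors
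\begin{equation}\label{1.2}
H_{p_j}/\pa_\tau p_j,\qquad p_j(z)=p(0,\xi_j,z),\quad \xi_j\ \text{a multiple real root}.
\end{equation}
The number of these roots, their multiplicities and the order of contact of the bicharacteristics with $\pa X$ are arbitrary.
\end{exa}

\begin{exa}
Suppose that all $\xi_j$ are simple. Then $\dot\Gamma=\R^{2n}$, and $\Delta$ is comparable to $|\mathcal D|$, where $\mathcal D$ is almost analytic near $z_0$. If $\mathcal D(z_0)\ne0$, then $C_b=\{0\}$. Let $\mathcal D(z_0)=0$ and $\pa_\tau\mathcal D(z_0)\ne0$. By Proposition \ref{cone} below and Hurwitz's theorem, $d\mathcal D(z_0)$ has no zeros in $\R^{2n}+i\Gamma_b$. So $d\mathcal D/\pa_\tau\mathcal D$ is real at $z_0$, and $C_b$ is the half line spanned by $H_{\mathcal D}/\pa_\tau\mathcal D$. This is the direction of the Rayleigh wave in the elliptic region, and of the boundary wave of a weakly stable problem in the hyperbolic region.
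\end{exa}

\begin{exa}
Let $N=\mu=1$ and let $p=(\xi-a)^2-r$ be strictly hyperbolic. Let $B$ have principal symbol $b_1(z)\xi+b_0(z)$ with $(b_1,b_0)\neq0$ at a glancing point $z_0$. At $z_0+\si(w+iv)$, $v\in\dot\Gamma$, we have $|r|\asymp\si$ and $\Delta\asymp|b_1(a\pm\sqrt r)+b_0|\ge c\si^{1/2}$. Thus $C_b(z_0)$ is the gliding direction, whether or not the Lopatinski determinant vanishes at $z_0$.
\end{exa}

\begin{rem}
For the wave equation with the Dirichlet condition our rays are the generalized broken bicharacteristics of \cite{V}. They may follow the boundary at strictly diffractive points, which the finer theorem of \cite{MS} excludes. Such a refinement cannot be expressed through the cones. Indeed, take for $B$ the wave operator of the boundary. This problem is well posed and has the same cones as the Dirichlet problem, but singularities travel along all gliding rays.
\end{rem}

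The proof transfers the analytic theory to $C^\infty$ coefficients. At frequency $1/h$ we remove from the coefficients the frequencies larger than $1/\si$, where $\si$ is a small power of $h$. This changes the operators by $O(h^\infty)$, and it allows us to conjugate them by microlocal weights $e^{\si\phi/h}$. Such weights do not tolerate an error $O(h^\infty)$ in the equation. We use (W), and a causal filter in $t$, to make the error exponentially small by an $O(h^\infty)$ change of the solution. In Section 2 we show that \eqref{1.1} implies polynomial bounds in a full neighborhood of $z_0$. The tool is the local form of Bochner's tube theorem \cite{Ko}, on which the theory of microhyperbolicity \cite{KK} also rests. Section 3 contains the weighted estimates, which adapt the FBI method of \cite{S2}, \cite{Ma}. The rays are constructed in Section 4.

\section{Cones}

All statements are local, so we regard the coefficients as $C_0^\infty$ functions on the whole space. Of their almost analytic extensions we use only that the value at $z+\zeta$, with $z$ real and $\zeta$ complex, differs from the Taylor polynomial of degree $J$ at $z$ by $O(|\zeta|^{J+1})$. The letter $k$ denotes large constants. A bound for the inverse of an operator includes the assertion that the inverse exists.

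The first lemma is a quantitative form of the argument in \cite[Lemma 2.5.11]{H3}.

\begin{lem}\label{disc}
Let $\cM$ be an entire function on $\C^q$ whose values are bounded operators between two Banach spaces. Let $v_0,v_1,v_2\in\R^q$ and $0<\ep<1/2$. Assume that $\|\cM(w+iv)^{-1}\|\le M$ for $v\in[v_0,v_1]\cup[v_0,v_2]$ and real $w$ with $|w|\le\ep^{-1/2}(|v_1-v_0|+|v_2-v_0|)$. Then $\|\cM(iv)^{-1}\|\le M$ for
\[
v=v_0+s_1(v_1-v_0)+s_2(v_2-v_0),\qquad s_1,s_2\ge0,\quad s_1+s_2\le1-\ep .
\]
\end{lem}

\begin{proof}
Put $\mathcal N(\zeta)=\cM\big(i(v_0+\sum\zeta_j(v_j-v_0))\big)$, where $\zeta_j=s_j+ir_j$. For $0\le c\le1-\ep$ let
\[
D_c=\{\zeta\in\C^2:\ s_1,s_2\ge0,\ s_1+s_2\le1,\ \zeta_1+\zeta_2-\ep(\zeta_1^2+\zeta_2^2)=c\}.
\]
The real part of the equation is $s_1+s_2-\ep|s|^2+\ep|r|^2=c$. It shows that $|r|\le\ep^{-1/2}$, that $D_0=\{0\}$, and that $s_1+s_2=1$ forces $s_1s_2=0$. Thus $D_c$ is a compact piece of a smooth complex curve whose boundary lies in $\{s_1s_2=0\}$, where $\|\mathcal N^{-1}\|\le M$. If $\mathcal N$ is invertible on $D_c$, the maximum principle gives $\|\mathcal N^{-1}\|\le M$ on $D_c$.

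The set of such $c$ contains $0$, and it is open by compactness. It is also closed. Indeed, a point of $D_c$ with $s_1s_2>0$ is a limit of points of $D_{c'}$ as $c'\to c$, and the uniform bound passes to the limit. Finally, every real $(s_1,s_2)$ in the statement lies on some $D_c$.
\end{proof}

Let $\cM_\lambda(z)$ be a family of bounded operators, smooth in $\lambda\ge0$ and in $z\in\R^q$ near $z_0$, and extended almost analytically in $z$. We call a compact set $K\subset\R^q$ \emph{regular} if for some $k$
\begin{equation}\label{2.1}
\|\cM_\lambda(z+i\si v)^{-1}\|\le\si^{-k}
\end{equation}
for $v\in K$, real $z$ and $\lambda,\si,|z-z_0|<1/k$. We call $K$ \emph{pointwise regular} if for every $R$ there is $k$ such that \eqref{2.1} holds for $v\in K$, $\lambda=0$, $\si<1/k$ and real $z$ with $|z-z_0|\le R\si$.

\begin{lem}\label{scale}
Let $e\in\R^q$ and assume that $\{e\}$ is regular. Let $\Gamma$ be the interior of the set of $v$ for which $[e,v]$ is pointwise regular. Then $\Gamma$ is a convex cone containing $e$, and every compact subset of $\Gamma$ is regular.
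\end{lem}

\begin{proof}
Let $\cG$ be the open cone of vectors which have a regular neighborhood. Its compact subsets are regular. Suppose that $[v_0,v_1]\cup[v_0,v_2]\subset\cG$. We prolong the two segments slightly and apply Lemma \ref{disc}, with a fixed small $\ep$, to their small translates multiplied by $\si$. For $\cM$ we take a Taylor polynomial of $\cM_\lambda$ at $z$ whose error $O(\si^{k+1})$ is absorbed by a Neumann series. It follows that the triangle $v_0v_1v_2$ lies in $\cG$. By induction along polygonal paths, the components of $\cG$ are convex.

We claim that if $[e,v]$ is pointwise regular and $0<\theta<1$, then the set
\begin{equation}\label{2.2}
\{e+s(v'-e):\ 0\le s\le\theta,\ |v'-v|\le c\}
\end{equation}
is regular for some $c>0$. Taking $v=e$ then gives $e\in\cG$, and taking general $v$ shows that $\Gamma$ is contained in the component of $e$ in $\cG$. The opposite inclusion follows from convexity. So the claim implies the lemma.

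Put $\ep_{j+1}=\ep_j^{3/2}$, $\theta_1=1$ and $\theta_{j+1}=\theta_j(1-3\ep_j^{1/2})$, where $\ep_1<1/16$ is so small that all $\theta_j>\theta$. With $C_0=2|e|+|v|+1$ and a small $\alpha>0$ set
\[
\si_j=\alpha\ep_j,\qquad r_j=\alpha\Big(1+C_0\sum_{i\ge j}\ep_i^{1/2}\Big).
\]
We prove by induction that for small $\lambda$ and $v'$ near $v$
\begin{equation}\label{2.3}
\big\|\cM_\lambda\big(z+i\si_j(e+s(v'-e))\big)^{-1}\big\|\le\si_j^{-k},\qquad 0\le s\le\theta_j,\ \ |z-z_0|\le r_j .
\end{equation}
The ratio $R=r_1/\si_1$ does not depend on $\alpha$. Choose $k$ larger than the exponent of pointwise regularity for this $R$, and larger than $2k_0$, where $k_0$ is the exponent in \eqref{2.1} for $\{e\}$. Then fix $\alpha$ small. For $j=1$ the estimate holds with a smaller exponent when $\lambda=0$ and $v'=v$. By continuity it holds for small $\lambda$ and $v'$ near $v$.

Assume \eqref{2.3} and let $|z-z_0|\le r_{j+1}$. We apply Lemma \ref{disc}, with $\ep=\ep_j$, to the Taylor polynomial of degree $2k+1$ at $z$ and to
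\[
v_0=\si_je,\qquad v_1=\si_j\big(e+\theta_j(v'-e)\big),\qquad v_2=\ep_j\si_je .
\]
The real displacements needed are at most $C_0\alpha\ep_j^{1/2}=r_j-r_{j+1}$. This is $O(\si_j^{1/2})$, so the Taylor error is $O(\si_j^{k+1})$, and it is at most $\si_j^k/4$ if $\alpha$ is small. On $[v_0,v_1]$ we have \eqref{2.3}. On $[v_0,v_2]$ we have the bound $(\ep_j\si_j)^{-k_0}\le\si_j^{-k}$.

Let $\si_{j+1}\le\si\le\si_j$ and $0\le s\le\theta_{j+1}$, and put $\vartheta=\si/\si_j\ge\ep_j^{1/2}$. The point $\si(e+s(v'-e))$ has the coordinates
\[
s_1=\vartheta s/\theta_j\le\vartheta-3\ep_j,\qquad s_2=(1-\vartheta)/(1-\ep_j)\le1-\vartheta+2\ep_j .
\]
Hence at this point the inverse of $\cM_\lambda$ is bounded by $2\si_j^{-k}$. Since $2\si_j^{-k}\le\si_{j+1}^{-k}$, this gives \eqref{2.3} for $j+1$. It also gives the bound $2\si^{-k}$ for all $\si\le\si_1$ and $|z-z_0|\le\alpha$. Thus \eqref{2.2} is regular.
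\end{proof}

We first apply this to $p$. In the interior we recover a known property of hyperbolic symbols (cf. \cite{Br}, \cite{W3}).

\begin{lem}\label{pol}
{\rm (a)} Let $\rho_0\in\Sigma$ be an interior point and let $K\subset\Gamma(\rho_0)$ be compact. Then $|p(\rho+i\si v)|\ge\si^k$ for $v\in K$, real $\rho$ near $\rho_0$ and small $\si$. Moreover $K\subset\Gamma(\rho)$ for $\rho\in\Sigma$ near $\rho_0$.

{\rm (b)} Let $K\subset\Gamma(z_0,\xi_j)$ be compact. Then $|p(x,\xi+i\si\kappa,z+i\si v)|\ge\si^k$ for $(v,\kappa)\in K$, real $(\xi,z)$ near $(\xi_j,z_0)$, small $x\ge0$ and small $\si$. If $\rho=(x,\xi,z)$ is such a zero of $p$, then $K\subset\Gamma(z,\xi)$ when $x=0$. When $x>0$, the vectors of $K$, with $x$-component zero, belong to $\Gamma(\rho)$.
\end{lem}

\begin{proof}
Take $\cM=p$, with the parameter $\lambda=x$ in case (b). By (H) we have $|p(\rho+i\si e)|\ge c\si^d$, so $\{e\}$ is regular. Segments in the cone of the localization are pointwise regular, because the localization has no zeros in the tube over its cone. Lemma \ref{scale} gives the lower bounds.

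We may assume that $K$ is convex and has $e$ in its interior. A Taylor polynomial of high degree at a nearby zero $\rho$ has no zeros in $\si(\{|w|<1\}+iK)$ for small $\si$. By Hurwitz's theorem the localization at $\rho$, with $x$ fixed in case (b), has no zeros in the interior of $iK$. As it is homogeneous, the inclusions follow after enlarging $K$ slightly.
\end{proof}

Since $p$ is monic in $\xi$, part (b) shows that the roots near $\xi_j$ have distance at least $\si^k$ from the line $\Im\xi=\si\kappa_j$, with a new $k$. For given $v$ the admissible $\kappa_j$ form an interval. So the space $E^+(z+i\si v)$ of the Introduction is well defined and continuous in $v\in\dot\Gamma(z_0)$. In particular it has dimension $\mu$. We have
\begin{equation}\label{2.4}
\Delta^{-1/\mu}\le\|(b|_{E^+})^{-1}\|\le C\Delta^{-1}.
\end{equation}
If $\mu=0$ we put $\Delta=1$, and no estimate of this inverse is needed.

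\begin{lem}\label{lop}
We have $\Delta(z+i\si e)\ge\si^k$ for real $z$ near $z_0$ and small $\si$.
\end{lem}

\begin{proof}
By (L) the $d\times\mu$ matrix $\mathcal R=(b|_{E^+})^{-1}$ is defined for $\Im\tau<0$. It is continuous in all variables and holomorphic in $\tau$. A vector lies in $E^+$ if and only if it is annihilated by $\prod_{j=1}^d(A-\lambda_j)$ for some $\lambda_j$ with $\Im\lambda_j>0$. Hence $\mathcal R$ is a semialgebraic function of $\tau$, $\eta'$ and the values of the coefficients. The fibres of a semialgebraic family have a uniformly bounded number of connected components \cite{BCR}. So there is $\nu$, independent of $(y,\eta')$, such that each entry of $\mathcal R$, as a function of $\tau$, is constant or takes no value more than $\nu$ times.

By Cartwright's theorem \cite[Chapter 2]{Ha}, a holomorphic function $\sum a_j\zeta^j$ in the unit disc which takes no value more than $\nu$ times is bounded by $C_\nu\max_{j\le\nu}|a_j|\,(1-|\zeta|)^{-2\nu}$. We map the half plane onto the disc. The first $\nu+1$ Taylor coefficients are locally bounded in $(y,\eta')$ by continuity. Thus $\|\mathcal R(z+i\si e)\|\le C\si^{-2\nu}$, and \eqref{2.4} gives the result.
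\end{proof}

\begin{prop}\label{cone}
The set $\Gamma_b(z_0)$ is an open convex cone containing $e$. If $K\subset\Gamma_b(z_0)$ is compact, then $\Delta(z+i\si v)\ge\si^k$ for $v\in K$, real $z$ near $z_0$ and small $\si$. Moreover $K\subset\Gamma_b(z)$ for $z$ near $z_0$.
\end{prop}

\begin{proof}
Let $\Pi_j(z)$ be the Riesz projector of $A(0,z)$ for the eigenvalues near $\xi_j$. For $\kappa\in\C^l$ put $\mathcal A=A(0,z)-\sum\kappa_j\Pi_j(z)$ and
\[
\cM(z,\kappa):H^1(\R_+)^d\ni W\mapsto\big((D_x-\mathcal A)W,\ b(z)W(0)\big)\in L^2(\R_+)^d\times\C^\mu .
\]
This family is almost analytic near $(z_0,0)$. Let $\Gamma'$ be the open convex cone of all $(v,\kappa)$ with $(v,\kappa_j)\in\Gamma(z_0,\xi_j)$ for every $j$.

Consider a point $(z,\kappa')+i\si(v,\kappa)$, where $(z,\kappa')$ is real and close to $(z_0,0)$, and $(v,\kappa)$ lies in a compact subset of $\Gamma'$. There the eigenvalues of $\mathcal A$ have distance at least $\si^k$ from $\R$, and its spectral subspace for the upper half plane is $E^+(z+i\si v)$. The resolvent of $\mathcal A$ on $\R$ is $O(\si^{-kd}\langle\xi\rangle^{-1})$. By Fourier transformation, $D_x-\mathcal A$ has a right inverse of norm $O(\si^{-kd})$. Its kernel consists of the functions $e^{ix\mathcal A}W_0$ with $W_0\in E^+$, and their norms lie between $c|W_0|$ and $C\si^{-kd}|W_0|$. In view of \eqref{2.4}, $\cM^{-1}$ is bounded by a power of $1/\si$ if and only if $\Delta(z+i\si v)$ is bounded below by a power of $\si$.

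By Lemma \ref{lop} the set $\{(e,0)\}$ is therefore regular. If $\Gamma$ is the cone given by Lemma \ref{scale}, the same equivalence shows that $\Gamma_b(z_0)$ is the projection of $\Gamma\cap\Gamma'$. This proves the first two assertions.

For the last one, enlarge $K$ to a convex compact neighborhood of $K\cup\{e\}$. The real roots at $z$ are close to the $\xi_j$. By Lemma \ref{pol}(b) we have $K\subset\dot\Gamma(z)$, and the spaces $E^+$ defined from $z$ and from $z_0$ coincide for small $\si$. So \eqref{1.1} holds at $z$.
\end{proof}

\section{Weighted estimates}

A \emph{time function} at an interior point $\rho_0\in\Sigma$ is a linear function $\phi$ with $H_\phi\in\Gamma(\rho_0)$. A time function at a boundary point $z_0$ is a function
\[
\phi=\ell(z)+x\beta(\xi),\qquad H_\ell\in\Gamma_b(z_0),\qquad (H_\ell,-\beta(\xi_j))\in\Gamma(z_0,\xi_j)\ \text{ for all }j,
\]
where $\ell$ is linear and $\beta$ is smooth, and constant near each $\xi_j$ and near $\pm\infty$. These functions are continuous on $\Sigma$. Lemma \ref{pol} and Proposition \ref{cone} show that a time function at one point agrees, near each nearby point of $\Sigma$, with a time function at that point.

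Throughout this section $u$ is an extendible distribution with $Pu\in C^\infty(X)$. We fix $\rho_0\in\Sigma\setminus\WF(Bu)$ and time functions $\phi_1,\dots,\phi_I$ at $\rho_0$. We treat a boundary point $\rho_0=z_0$, and explain the simpler interior case at the end. With the maximum norm, put
\[
\Omega_r=\{(x,\xi,z):\ 0\le x\le r,\ \xi\in\R,\ |z-z_0|\le r\}.
\]
Boundary points of $\Sigma$ are regarded as points with $x=0$ and arbitrary $\xi$.

Write $\phi_i=\ell_i+x\beta_i$. We use Lemma \ref{pol}(b) for compact neighborhoods of the convex hulls of the vectors $(H_{\ell_i},-\beta_i(\xi_j))$, $1\le i\le I$. We use Proposition \ref{cone} for a compact neighborhood of the convex hull of the $H_{\ell_i}$. Fix $k\ge1$ so that the resulting bounds for $(\xi-A)^{-1}$ and $(b|_{E^+})^{-1}$ are $\si^{-k}$. Choose $r_0$ so that these bounds apply, and all $\beta_i$ are constant, for $|\xi-\xi_j|\le2r_0$. Finally let $r$ be small compared with $r_0$. We also require that $\Omega_{2r}$ does not meet $\WF(Bu)$, and that its projection $\cB$ to $X$ lies in a set $\omega$ given by (W).

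Consider a weight
\begin{equation}\label{3.1}
\phi=\ep\log\sum_{i=1}^I e^{(\phi_i-\alpha_i)/\ep},\qquad\ep>0,\ \ \alpha_i\in\R .
\end{equation}
At each point $d\phi$ is a convex combination of the $d\phi_i$. We assume that for some $s\in\R$ and $\delta>0$
\begin{equation}\label{3.2}
\begin{split}
&\phi>3\delta\ \text{ on }(\Omega_{2r}\setminus\Omega_{r/2})\cap\{t\ge s-2\delta\},\\
&\phi>3\delta\ \text{ on }\WF(u)\cap\Omega_{2r}\cap\{s\le t\le s+\delta\}.
\end{split}
\end{equation}
Take $\chi\in C_0^\infty(\omega)$, supported in $t\ge s$ and equal to $1$ near $\cB\cap\{t\ge s+\delta\}$. Put $u_0=\chi u$, $\cP=(P,B)$ and $F=(f,g)=\cP u_0$. By \eqref{3.2}, $F$ is microlocally smooth on $\Omega_{2r}\cap\{\phi\le3\delta\}$.

For $w=y-i\eta$, $\zeta=\xi+ix$ and small $h>0$ define
\begin{align*}
Tg(w)&=\int e^{-(w-\tilde y)^2/2h}g(\tilde y)\,d\tilde y,\\
\cT f(\zeta,w)&=\frac1h\int_0^\infty e^{-(i\zeta\tilde x+\tilde x^2/2)/h}\,Tf(\tilde x,w)\,d\tilde x .
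\end{align*}
We recall some facts from \cite{De}, \cite{Ma}. The transform $\mathbf T=c_nh^{-3n/4}e^{-\eta^2/2h}T$ is an isometry on $L^2$, and the kernel of $\mathbf T\mathbf T^*$ is $O(h^{-n}e^{-|z-z'|^2/4h})$. A point is outside $\WF(g)$ if and only if $\mathbf Tg=O(h^\infty)$ near it. This also holds for distributions with values in a Hilbert space. Up to a power of $h$, $e^{-(x^2+\eta^2)/2h}|\cT f|$ is the modulus of the transform $\mathbf T$, in $n+1$ variables, of $f$ extended by zero.

Put $\Psi_0=(x_+^2+\eta^2)/2$. We call an $h$-dependent $f$ \emph{tempered} if it is bounded by a power of $1/h$ in $L^\infty(\R_+;H^{-L}(\R^n))$ for some $L$. Then $|\cT f|\le h^{-C}e^{\Psi_0/h}$ for $x\le r$ and $|z-z_0|\le r$. There is an additional factor $e^{-c/h}$ when $(x_+,y)$ stays away from $\supp f$. We call a tempered $f$ \emph{negligible} if for some $c>0$
\[
|\cT f|\le Ce^{(\Psi_0-c)/h}\quad\text{whenever }(x_+,\xi,z)\in\Omega_r\cap\{\phi\le\delta\}.
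\]
The same words are used for boundary data, with $T$ in place of $\cT$ and $x=0$.

\begin{lem}\label{split}
One can write $F=F'+F''$, where $F''$ is negligible, and $F'$ is $O(h^\infty)$ in $C^\infty$ and supported in a fixed compact subset of $\omega\cap\{t\ge s-\delta\}$.
\end{lem}

\begin{proof}
Put $\phi_0=\phi|_{x=0}$ and $S=\{|z-z_0|\le2r,\ \phi_0\le3\delta\}$. Then $\mathbf Tg=O(h^\infty)$ on $S$, so $\mathbf T^*1_S\mathbf Tg$ is $O(h^\infty)$ in $C^\infty$. This function is exponentially small outside any neighborhood of $\supp g$. We multiply it by a cutoff equal to $1$ near $\supp g$ and call the result $g'$. By the bound for the kernel of $\mathbf T\mathbf T^*$, the transform $\mathbf T(g-g')$ is $O(e^{-c/h})$ at positive distance from the complement of $S$. So $g-g'$ is negligible.

Choose $\delta'>0$ so that $f$ is tangentially smooth on $S$ for $x\le\delta'$, and $|\phi-\phi_0|\le\delta$ for $0\le x\le2\delta'$. With a cutoff in $x$, write $f=f_1+f_2$, where $f_1$ is supported in $x\le\delta'$ and $f_2$ in $x\ge\delta'/2$. We split $f_1$ in the same way as $g$, with $x$ as a parameter. The remainder is negligible, because on $\Omega_r\cap\{\phi\le\delta\}$ either $x\ge2\delta'$ or $\phi_0\le2\delta$.

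For $f_2$ we use the transform in $n+1$ variables and the set
\[
\tilde S=\{|x|\le2r,\ |z-z_0|\le2r,\ \phi(x_+,\xi,z)\le3\delta\}.
\]
Since $\WF(f_2)\subset\{p=0\}$, the Fourier transform of $f_2$ decreases rapidly in a conic neighborhood of the $\xi$-axis. Hence $\mathbf Tf_2=O(h^\infty\langle\xi\rangle^{-\infty})$ on $\tilde S$. The preceding construction applies, with a cutoff supported in $x>0$. It gives the required bound for $x\ge0$. For $x<0$ the bound follows from the support of the remainder.
\end{proof}

From now on
\[
\si=h^{1/(8k)} .
\]
Let $\cP^h=(P^h,B^h)$ be obtained by replacing every coefficient $a$, except the leading coefficient of $P$, by the function $a^h$ whose Fourier transform is $\hat a(\theta)1_{|\theta|\le1/\si}$. Then $a^h-a=O(h^\infty)$ in $C^\infty$. The derivatives of the entire function $a^h$ are uniformly bounded at distance $O(\si)$ from the real space. So in that region $a^h$ differs from the almost analytic extension of $a$ by $O(h^\infty)$.

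The next lemma is the only place where (W) is used.

\begin{lem}\label{correct}
There is a family $u_h$, supported in a fixed compact subset of $\omega\cap\{t\ge s-\delta\}$, such that $\cP^hu_h$ is negligible and, for some $L$,
\[
D_x^j(u_h-u_0)=O(h^\infty)\quad\text{in }C(\overline{\R}_+;H^{-L}),\qquad j\le m .
\]
\end{lem}

\begin{proof}
Take $\chi_0,\chi_1\in C_0^\infty(\omega)$ with $\chi_0=1$ near $\cB\cup\supp\chi\cup\supp F'$ and $\chi_1=1$ near $\supp\chi_0$. Let $\mathcal F$ be the Fr\'echet space of smooth data supported in $\supp\chi_0\cap\{t\ge s-\delta\}$. The functions $v\in L^2_{\rm loc}(\omega)$ which vanish for $t<s-\delta$ and satisfy $\cP v\in\mathcal F$ form a Fr\'echet space. By (W), $\cP$ maps it onto $\mathcal F$. By the open mapping theorem there is $J\ge1$ such that every $\tilde F\in\mathcal F$ has a solution $v$ whose $L^2$ norm on a neighborhood of $\supp\chi_1$ is at most $C\|\tilde F\|_{C^J}$. Since the boundary is noncharacteristic, partial hypoellipticity \cite[Theorem B.2.9]{H2} gives, for large $L$,
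\begin{equation}\label{3.3}
[v]:=\sum_{j<J+m}\ \sup_x\|D_x^j(\chi_1v)(x)\|_{H^{-L}}\le C\|\tilde F\|_{C^J}.
\end{equation}
We take $L$ so large that $[u_0]<\infty$ as well.

Let $\varrho\in C_0^\infty(0,1)$ have integral $1$, let $\nu$ be the integer part of $1/h$, and let $L'$ be a large fixed integer. Define
\[
Q=q(D_t)\,\psi(hD_{y'}),\qquad q(\tau)=\hat\varrho(e^{-1/h}\tau)\Big(1-\Big(\frac{ih\tau}{1+ih\tau}\Big)^{\nu}\Big)^{L'},
\]
where $\psi\in C_0^\infty$ equals $1$ on a large ball. We need three properties of $Q$.

First, $(1+h\pa_t)^{-1}$ is a convolution with a function supported in $t\ge0$. So $Q$ preserves the property of vanishing for $t<s-\delta$. Second, $Q$ is smoothing, and
\[
|q(\tau)|\le C(\nu/|1+ih\tau|)^{L'}\le Ch^{-2L'}\langle\tau\rangle^{-L'} .
\]
Third, $q$ is uniformly bounded, and $1-q(\tau)=O(e^{-c/h})$ when $h\tau$ is bounded. Hence $1-Q$ maps tempered families to negligible ones.

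The operator $\cE=\cP^h-\cP$ has order less than $m$ in $D_x$, and its coefficients are $O(h^\infty)$. By the second property, if $L'$ is large enough,
\begin{equation}\label{3.4}
\|\chi_0Q\chi_0\cE v\|_{C^J}\le O(h^\infty)\,[v] .
\end{equation}
Moreover $\chi_0Q\chi_0\cE v\in\mathcal F$ when $v$ is $u_0$ or one of the solutions above. Put $F_1=-F'-\chi_0Q\chi_0\cE u_0$. Define successively $v_j$ as a solution of $\cP v_j=F_j$ satisfying \eqref{3.3}, and $F_{j+1}=-\chi_0Q\chi_0\cE v_j$. Then $\|F_1\|_{C^J}=O(h^\infty)$, and $\|F_{j+1}\|_{C^J}\le\frac12\|F_j\|_{C^J}$ for small $h$. So $\sum[v_j]=O(h^\infty)$.

Set $u_h=u_0+\chi_0\sum v_j$. Then $\cP^hu_h$ is tempered, and in a neighborhood of $\cB$
\[
\cP^hu_h=F''+(1-Q)\chi_0\cE\Big(u_0+\sum v_j\Big).
\]
The right-hand side is negligible, and so is every tempered family vanishing near $\cB$.
\end{proof}

We now introduce the weight on the transform side. It is chosen so that only the values $x\ge0$ of the coefficients matter near the characteristic set. Write $\phi=\phi_0(z)+x\beta(x,\xi,z)$. The function $\beta$ is smooth and bounded, and it is independent of $\xi$ for $|\xi-\xi_j|\le2r_0$. Put
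\[
\hat x=(x+\si\beta)_+,\qquad\Psi_b=\tfrac12\eta^2+\si\phi_0,\qquad\Psi=\Psi_b+\tfrac12\hat x^2 .
\]
For $x\le r$ and $|z-z_0|\le r$ the gradient of $\Psi$ is Lipschitz, uniformly in $h$, and
\begin{equation}\label{3.5}
\Psi=\Psi_0+\si\phi(x_+,\xi,z)+O(\si^2).
\end{equation}
With $(x,\xi,z)$ we associate the complex points
\begin{equation}\label{3.6}
\begin{split}
&x_*=\hat x(1+\si\beta_x+i\si\beta_\xi),\qquad\xi_*=\zeta-ix_*,\\
&z_b=z+\si(\nabla\phi_0+iH_{\phi_0}),\qquad z_*=z_b+\si\hat x(\nabla_z\beta+iH^z_\beta),
\end{split}
\end{equation}
where $H^z$ is the Hamilton field in the variables $z$. Let $U={}^t(u_h,hD_xu_h,\dots,(hD_x)^{m-1}u_h)$, $G=\cT U$ and $G_b=T(U|_{x=0})$. The quantities
\[
M=\sup_{x\le r,\ \xi\in\R,\ |z-z_0|\le r}e^{-\Psi/h}|G|,\qquad M_b=\sup_{|z-z_0|\le r}e^{-\Psi_b/h}|G_b|
\]
are finite for each $h$.

\begin{lem}\label{symbol}
For $x\le r/2$, $\xi\in\R$ and $|z-z_0|\le r/2$ we have
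\begin{align}
|(\xi_*-A(x_*,z_*))G+iG_b|&\le(Ch^{1/2}M+h^{-C})\,e^{\Psi/h},\label{3.7}\\
|b(z_b)G_b|&\le(Ch^{1/2}M_b+h^{-C})\,e^{\Psi_b/h}.\label{3.8}
\end{align}
\end{lem}

\begin{proof}
The vector $U$ satisfies $hD_xU-\mathbf AU={}^t(0,\dots,0,h^mP^hu_h)$. The entries of $\mathbf A$ are sums of constants and terms $h^ja^h(hD_y)^\alpha$, and the terms with $j\ge1$ come from the lower order part of $P$. The right-hand side is negligible. By \eqref{3.5} its transform is $O(h^{-C}e^{\Psi/h})$, both where $\phi(x_+,\xi,z)\le\delta$ and where $\phi(x_+,\xi,z)>\delta$. Direct calculation gives
\begin{align*}
\cT(hD_xU)&=(\zeta+h\pa_\zeta)G+iG_b,\qquad\cT(hD_yU)=hD_wG,\\
\cT(e^{i(\theta_0x+\theta'\cdot y)}U)&=e^{i\theta'\cdot w-h\theta'^2/2}\,G(\zeta-h\theta_0,w+ih\theta').
\end{align*}

Fix $(\zeta,w)$ and write $z_*=(y_*,\eta_*)$. The formulas \eqref{3.6} say that
\[
2\pa_\zeta\Psi=-ix_*,\qquad2\pa_w\Psi=i\eta_*,\qquad y_*=w+i\eta_* .
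\]
Define a holomorphic function $\Phi$ by
\[
G(\zeta+\zeta',w+w')=e^{(\Psi(\zeta,w)-ix_*\zeta'+i\eta_*\cdot w')/h}\,\Phi(\zeta',w').
\]
Since $\nabla\Psi$ is Lipschitz, $|\Phi|\le CM$ on the ball of radius $h^{1/2}$. By Cauchy's inequalities $\pa^\alpha\Phi=O(h^{-|\alpha|/2}M)$ on the ball of half that radius. In particular $h\pa_\zeta G=-ix_*G+O(h^{1/2}Me^{\Psi/h})$.

For $|\theta|\le1/\si$ the point $(-h\theta_0,ih\theta')$ lies in the smaller ball. Therefore
\begin{align*}
\cT\big(e^{i(\theta_0x+\theta'\cdot y)}(hD_y)^\alpha U\big)
&=e^{i(\theta_0x_*+\theta'\cdot y_*)-h\theta'^2/2}e^{\Psi/h}\big((\eta_*+hD_{w'})^\alpha\Phi\big)(-h\theta_0,ih\theta')\\
&=e^{i(\theta_0x_*+\theta'\cdot y_*)}\eta_*^\alpha G+O\big(h^{1/2}\langle\theta\rangle^2Me^{\Psi/h}\big).
\end{align*}
Here we used that $\Im(x_*,y_*)=O(\si)$, so that the exponential factor is bounded. We integrate against $\hat a(\theta)$ over $|\theta|\le1/\si$. This gives $a^h(x_*,y_*)\eta_*^\alpha G$ with an error $O(h^{1/2}Me^{\Psi/h})$. Replacing $a^h$ by $a$ and dropping the terms with $j\ge1$ causes smaller errors. This proves \eqref{3.7}. The same calculation without the variable $\zeta$, applied to the boundary conditions, proves \eqref{3.8}.
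\end{proof}

\begin{lem}\label{bound}
We have $M+M_b\le h^{-C}$ for small $h$.
\end{lem}

\begin{proof}
Suppose first that $x>r/2$ or $|z-z_0|>r/2$. By \eqref{3.2}, either $\phi(x_+,\xi,z)>3\delta$ or $t<s-2\delta$. In the first case $\Psi\ge\Psi_0$. In the second case $(x_+,y)$ stays away from $\supp u_h$. Hence $e^{-\Psi/h}|G|\le h^{-C}$ at these points, and likewise $e^{-\Psi_b/h}|G_b|\le h^{-C}$ if $|z-z_0|>r/2$.

Now let $x\le r/2$ and $|z-z_0|\le r/2$. The equation $x+\si\beta=0$ defines a graph $\Lambda$ over the $\xi$-axis, contained in $|x|\le C\si$. On and above $\Lambda$ we claim that
\begin{equation}\label{3.9}
\|(\xi_*-A(x_*,z_*))^{-1}\|\le\si^{-k}.
\end{equation}
If $|\xi-\xi_j|\le r_0$, then $\beta_\xi=0$. So $x_*$ is real, $0\le x_*\le r$, and
\[
\Im(z_*,\xi_*)=\si\,(H^z_\phi,-\phi_x)+O(\si^2).
\]
The vector $(H^z_\phi,-\phi_x)$ is a convex combination of the $(H_{\ell_i},-\beta_i(\xi_j))$, and \eqref{3.9} follows from Lemma \ref{pol}(b). For all other $\xi$, the matrix in \eqref{3.9} differs by $O(r+\si)$ from $\xi-A(0,z_0)$, whose inverse is bounded. This proves the claim.

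By \eqref{3.7}, \eqref{3.9} and $\Psi\ge\Psi_b$ we can estimate $e^{-\Psi/h}|G|$ on and above $\Lambda$. On and below $\Lambda$ we have $\Psi=\Psi_b$, and $G$ is bounded and holomorphic in $\zeta$. So the maximum principle extends the estimate to that region. Altogether
\begin{equation}\label{3.10}
M\le C\si^{-k}(M_b+h^{1/2}M+h^{-C}).
\end{equation}

Let $D$ be the part of a large fixed disc in the $\zeta$-plane which lies below $\Lambda$. On $\pa D$ we have $x_*=0$, $\xi_*=\zeta$, $z_*=z_b$ and $\Psi=\Psi_b$, and \eqref{3.9} holds. Multiply \eqref{3.7} by $(\zeta-A(0,z_b))^{-1}$ and integrate over $\pa D$. Since $\oint G\,d\zeta=0$, we get
\[
|\Pi^-G_b|\le C\si^{-k}(h^{1/2}M+h^{-C})\,e^{\Psi_b/h},
\]
where $\Pi^-$ is the Riesz projector of $A(0,z_b)$ for $D$. Near $\xi_j$ the curve $\Lambda$ is the horizontal line $x=\si\kappa_j$, with $\kappa_j=-\phi_x(0,\xi_j,z)+O(\si)$. As $(H_{\phi_0},\kappa_j)\in\Gamma(z_0,\xi_j)$, the kernel of $\Pi^-$ is $E^+(z_b)$. Proposition \ref{cone} now gives
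\[
|(1-\Pi^-)G_b|\le\si^{-k}\big(|b(z_b)G_b|+C|\Pi^-G_b|\big).
\]
Together with \eqref{3.8} this yields
\[
M_b\le C\si^{-2k}\big(h^{1/2}(M+M_b)+h^{-C}\big).
\]
We insert this in \eqref{3.10}. Since $\si^{-3k}h^{1/2}=h^{1/8}$, the terms containing $M+M_b$ are absorbed.
\end{proof}

In the following statement $\Omega_r$ denotes the cube $\{|\rho-\rho_0|\le r\}$ if $\rho_0$ is an interior point.

\begin{prop}\label{lens}
Let $\phi_1,\dots,\phi_I$ be time functions at $\rho_0\in\Sigma\setminus\WF(Bu)$. For all sufficiently small $r$ the following holds. If a weight \eqref{3.1} satisfies \eqref{3.2}, then $\WF(u)$ does not meet $\Omega_{r/2}\cap\{\phi<0,\ t>s+\delta\}$.
\end{prop}

\begin{proof}
Let $\rho_0$ be a boundary point and let $\rho$ belong to the last set. Let $U_0$ be formed from $u_0$ as $U$ was formed from $u_h$. By Lemma \ref{bound} and \eqref{3.5}, $e^{-\Psi_0/h}|G|\le h^{-C}e^{-c\si/h}$ near $\rho$. Lemma \ref{correct} then gives
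\[
e^{-\Psi_0/h}\,\cT U_0=O(h^\infty)\quad\text{near }\rho ,
\]
uniformly in $\xi$ if $\rho$ is a boundary point. Recall that $u_0=u$ near the base point of $\rho$. If $x>0$ at $\rho$, it follows that $\rho\notin\WF(u)$.

Let $\rho$ be a boundary point. One integration by parts gives $e^{-\Psi_0/h}\cT U_0=O(h^{-C}\langle\xi\rangle^{-1})$. So the $L^2$ norm of this function with respect to $\xi$ is $O(h^\infty)$. We apply Plancherel's formula in $\xi$ and integrate over $0\le x\le\delta'$, with $\delta'$ small. The result is
\[
\|\mathbf TU_0(\cdot,z)\|_{L^2(0,\delta')}=O(h^\infty)\quad\text{for $z$ near }\rho .
\]
Thus the $L^2(0,\delta')$-valued distributions $D_x^ju$, $j<m$, are microlocally smooth in a neighborhood of $\rho$. The equation gives the same for all $j$, in the same neighborhood. Hence $\rho\notin\WF(u)$.

If $\rho_0$ is an interior point, we treat $x$ as one of the variables $y'$ and use only the transform $T$. We split $f$ as $g$ was split in Lemma \ref{split}. In Lemma \ref{correct} the filter $Q$ acts in all variables and $[v]=\|\chi_1v\|_{H^{-L}}$. Put $\Psi_b=(\xi^2+\eta^2)/2+\si\phi$ and $M_b=\sup_{\Omega_r}e^{-\Psi_b/h}|Tu_h|$. The proof of \eqref{3.8} gives, on $\Omega_{r/2}$,
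\[
\big|P_m\big(\rho+\si(\nabla\phi+iH_\phi)\big)\,Tu_h\big|\le(Ch^{1/2}M_b+h^{-C})\,e^{\Psi_b/h}.
\]
By Lemma \ref{pol}(a) the inverse of this matrix is bounded by $\si^{-k}$, for a suitable choice of $k$. On $\Omega_r\setminus\Omega_{r/2}$ we use \eqref{3.2} as before. So $M_b\le h^{-C}$, and the conclusion follows.
\end{proof}

\section{Propagation of singularities}

We construct the rays as limits of polygons, as is done in \cite{MS}. Put $Z=\WF(u)\setminus\WF(Bu)$. By the \emph{coordinates} at a point of $\Sigma$ we mean the components of $(x,z)$ at a boundary point, and those of $(x,\xi,z)$ at an interior point. Since the cones are open, $t\pm\ep_0\varphi$ is a time function for every coordinate $\varphi$ and small $\ep_0>0$.

\begin{lem}\label{step}
Let $\phi_1,\dots,\phi_I$ be time functions at $\rho_0\in Z$, and let $V$ be a neighborhood of $\rho_0$ in $\Sigma$. For every $\rho\in Z$ close to $\rho_0$ and every $\lambda\in(0,\lambda_0)$, with $\lambda_0>0$ independent of $\rho$, there is $\rho'\in Z\cap V$ such that
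\[
t(\rho')=t(\rho)-\lambda,\qquad\phi_i(\rho')\le\phi_i(\rho),\quad i=1,\dots,I .
\]
\end{lem}

\begin{proof}
We add the functions $t\pm\ep_0\varphi$ to the list. Then
\[
\phi_*(\rho'):=\max_i\big(\phi_i(\rho')-\phi_i(\rho)\big)\ge t(\rho')-t(\rho)+\ep_0|\rho'-\rho|,
\]
where the distance is the maximum norm in the coordinates at $\rho_0$. Take $r$ as in Proposition \ref{lens}, with $\Omega_{2r}\cap\Sigma\subset V\setminus\WF(Bu)$. Let $\rho\in Z\cap\Omega_{r/4}$ and $\lambda<\lambda_0=\ep_0r/16$, and put $s=t(\rho)-\lambda$.

Suppose that no $\rho'$ exists. Then $\phi_*\ge2\alpha$ on the compact set $\WF(u)\cap\Omega_{2r}\cap\{t=s\}$, for some $\alpha\in(0,\lambda]$. In \eqref{3.1} take $\alpha_i=\phi_i(\rho)+\alpha$ and $\ep\log I<\alpha$, so that $\phi_*-\alpha\le\phi<\phi_*$. Then $\phi(\rho)<0$, and $\phi\ge\alpha$ on that compact set. On $\Omega_{2r}\setminus\Omega_{r/2}$, for $t\ge s-\lambda$, we have $\phi\ge\ep_0r/4-3\lambda\ge\lambda$. So \eqref{3.2} holds for small $\delta$, and Proposition \ref{lens} gives $\rho\notin\WF(u)$. This is a contradiction.
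\end{proof}

\begin{thm}\label{main}
Assume {\rm (H)}, {\rm (L)} and {\rm (W)}. Let $u$ be an extendible distribution in $X$ with $Pu\in C^\infty(X)$, and let $\rho_0\in\WF(u)\setminus\WF(Bu)$. Then there is a ray
\[
\gamma:(t_1,t_0]\to\WF(u)\setminus\WF(Bu),\qquad-\infty\le t_1<t_0,\quad\gamma(t_0)=\rho_0,
\]
which has no limit point in $\Sigma\setminus\WF(Bu)$ as $t\downarrow t_1$.
\end{thm}

\begin{proof}
Call a time function rational if the coefficients of its linear part, and at a boundary point also the numbers $\beta(\xi_j)$, are rational. On $\Sigma$, near the point considered, such a function agrees with a member of a fixed countable set of functions. By the remark at the beginning of Section 3 we can therefore choose a sequence of pairs $(\phi_i,V_i)$ with two properties. First, $V_i$ is open in $\Sigma$, and $\phi_i$ agrees with a time function near every point of $\overline V_i$. Second, every rational time function at any $\rho\in\Sigma$ agrees near $\rho$ with some $\phi_i$ for which $\rho\in V_i$.

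We say that a continuous curve in $Z$, parametrized by $t$, is \emph{monotone} if each $\phi_i$ is nondecreasing on every time interval during which the curve stays in $V_i$. The functions $t\pm\ep_0\varphi$ show that the coordinates are locally Lipschitz along a monotone curve. Rational time functions are dense, so (i) holds at each interior point of differentiability. For (ii), let $\ell$ be rational with $H_\ell\in\Gamma_b(z(t))$. Choose rational values $\beta(\xi_j)$ which make $\ell+x\beta$ a time function. This function equals $\ell$ on the boundary, so $\ell$ is nonnegative on the difference quotients in (ii) for large $\nu$. Thus monotone curves are rays.

We show that a monotone curve ends at any given $\rho_0\in Z$. Let $Z_0=Z\cap\Omega_r$, with $r$ so small that $Z_0$ is compact. Fix $\nu$. At each $\rho_1\in Z_0$ apply Lemma \ref{step} to those $\phi_i$, $i\le\nu$, for which $\rho_1\in\overline V_i$, taking $V$ small and disjoint from the other $\overline V_i$, $i\le\nu$. By compactness there is $\lambda_\nu<1/\nu$ such that every $\rho\in Z_0$ has a predecessor $\rho'\in Z$ with
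\[
t(\rho')=t(\rho)-\lambda_\nu,\qquad\phi_i(\rho')\le\phi_i(\rho)\ \text{ whenever }i\le\nu\text{ and }\rho\in V_i .
\]
Finitely many of the pairs, coming from the functions $t\pm\ep_0\varphi$, show that for large $\nu$ one step changes $(x,z)$ by at most $C\lambda_\nu$, with $C$ independent of $\nu$. The same is true of $\xi$ on each compact set of interior points. So the successive predecessors of $\rho_0$ remain in $Z_0$ during a time independent of $\nu$.

By the Arzel\`a--Ascoli theorem, a subsequence of these chains converges, uniformly in $(x,z)$, and locally uniformly in $\xi$ at the times where the limit has $x>0$. The limit is a continuous curve in $Z_0$ ending at $\rho_0$. The inequalities for the $\phi_i$ pass to the limit, so the curve is monotone.

Monotone curves can be joined together. By Zorn's lemma there is a maximal one ending at $\rho_0$, and by what we have just proved its interval $(t_1,t_0]$ is open on the left. Suppose that it has a limit point $\rho_*\in\Sigma\setminus\WF(Bu)$ as $t\downarrow t_1$. Then $\rho_*\in Z$ and $t_1=t(\rho_*)$. The Lipschitz bounds near $\rho_*$ show that the curve converges to $\rho_*$. Adding this point gives a longer monotone curve, which is impossible.
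\end{proof}

Combining Theorem \ref{main} with Example \ref{ex1}, and with the existence theorems of \cite{Kr} and \cite{Sa} which give (W), we obtain the following.

\begin{cor}
Consider a strictly hyperbolic first order system as in \cite{Kr}, or a strictly hyperbolic scalar equation as in \cite{Sa}, with boundary conditions satisfying the uniform Lopatinski condition. Let $Pu$ and $Bu$ be smooth. Then every point of $\WF(u)$ is the endpoint of a ray in $\WF(u)$ which is inextendible into the past. In the interior this ray is a null bicharacteristic of $p$. Its times of contact with the boundary can accumulate only at glancing points, and there its limiting tangential velocities along the boundary are convex combinations of the gliding vectors \eqref{1.2}.
\end{cor}

\end{document}
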